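\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\def\R{\mathbb R}
\def\n{\nabla}
\def\De{\Delta}
\def\de{\delta}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\G{\Gamma}
\def\H{\mathcal H}
\def\lan{\langle}
\def\ran{\rangle}
\def\Vol{\operatorname{Vol}}

\begin{document}
\title[Osserman's theorem with the optimal constant]{Osserman's theorem in arbitrary dimension and codimension, with the optimal constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete minimal submanifold $M^n$ in $\R^{n+m}$ is affine if the squared Jacobian of its projection to some $(n-1)$-plane has infimum greater than $\frac{n-2}{n-1}$. No graph condition, properness or volume growth is assumed. For $n=2$ this is Osserman's theorem, and for $n\ge7$ the constant is optimal in every codimension. As a consequence we find, for $n\geq 7$, the best constant in the Bernstein theorem for entire minimal graphs of higher codimension with $n-1$ bounded partial derivatives.
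\end{abstract}
\maketitle

\section{Introduction}

Bernstein's theorem has two classical descendants which restrict only the Gauss map. Moser \cite{mo} proved that an entire minimal graph of codimension one with bounded slope is a hyperplane. Osserman \cite{o1,o2} proved that a complete minimal surface, of any codimension, is a plane if its normals omit a neighborhood of one direction; see also Chern \cite{ch}. One would like to have such theorems in all dimensions and codimensions, and to know how large the Gauss image is allowed to be.

Moser's theorem fails in higher codimension. The cone of Lawson-Osserman \cite{l-o} is a minimal graph on which the slope
$$\De_f=\Big[\det\Big(\de_{ij}+\sum_\alpha\frac{\partial f^\alpha}{\partial x^i}\frac{\partial f^\alpha}{\partial x^j}\Big)\Big]^{\frac12}$$
equals $9$. On the positive side, the work of Hildebrandt-Jost-Widman \cite{h-j-w}, Jost-Xin \cite{j-x} and Xin-Yang \cite{x-y} with convex functions on Grassmannian manifolds reached the bound $2$. Jost-Xin-Yang raised it to $3$ in \cite{jxy2}, and then refined their result as follows.

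\begin{thm}[\cite{jxy3}]\label{known}
Let $M$ be the graph of a smooth map $f:\R^n\to\R^m$, $n\ge3$, $m\ge2$, with parallel mean curvature. If $\De_f$ is bounded and
\begin{equation}\label{jxy}
\De_f\le\beta\Big(1+\Big(\frac{\partial f^1}{\partial x^n}\Big)^2\Big)^{\frac12}\qquad\text{for some }\beta<3,
\end{equation}
then $f$ is affine.
\end{thm}

None of these constants is known to be optimal. Less is known about Osserman's theorem in higher dimension. Solomon \cite{so} treated area-minimizing hypersurfaces with vanishing first Betti number whose Gauss image omits a neighborhood of a great $S^{n-2}$. Jost-Xin-Yang \cite{jxy1} and Ding \cite{d} treated embedded hypersurfaces with Euclidean volume growth whose Gauss image omits a neighborhood of a half-equator. The results of \cite{jxy3} for non-graphical submanifolds of higher codimension assume volume doubling and a Poincar\'e inequality.

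The two questions belong to one family. Fix a $k$-dimensional subspace $E\subset\R^{n+m}$, $k\le n$, and let $J\in[0,1]$ be the Jacobian of the orthogonal projection from $M^n$ to $E$. Which lower bound on $J$ forces a complete minimal submanifold to be flat? For $k=n$ we have $J=\De_f^{-1}$, and this is the Lawson-Osserman problem. For $k\le n-2$ no bound does, since the product of a catenoid with $\R^{n-2}$ has $J\equiv1$ for a suitable $E$. The remaining case is $k=n-1$. For surfaces it is Osserman's theorem, and any positive bound works. The present paper is devoted to this case, and {\it from now on $\dim E=n-1$}. All submanifolds are connected, immersed and without boundary, and $n\ge2$.

\begin{thm}\label{main}
Let $M^n$ be a complete minimal submanifold of $\R^{n+m}$. If
\begin{equation}\label{hyp}
\inf_M J^2>\frac{n-2}{n-1},
\end{equation}
then $M$ is an affine $n$-plane. For every $n\ge7$ there is a non-flat properly embedded minimal hypersurface in $\R^{n+1}$ with $J^2>\frac{n-2}{n-1}$ at every point. Hence for $n\ge 7$ the constant is optimal in every codimension.
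\end{thm}

For a hypersurface, (\ref{hyp}) says that the Gauss image lies in a tube of radius less than $\arctan\frac1{\sqrt{n-2}}$ around a great circle of $S^n$. In particular, the closure of the Gauss image of a non-flat complete oriented minimal hypersurface in $\R^4$ meets every Clifford torus of $S^3$. Such a tube contains a closed geodesic, so it carries no strictly convex function, and no condition on the winding of the Gauss map is imposed.

In codimension one, Bombieri-Giusti \cite{b-g} showed that an entire minimal graph with $n-1$ bounded partial derivatives is affine (see also Farina \cite{fa}). In higher codimension the size of the bound matters.

\begin{thm}\label{graph}
Let $M$ be the minimal graph of a smooth map $f:\R^n\to\R^m$, $n\ge3$. If
$$\sup_{\R^n}\ \det\Big(\de_{ij}+\sum_\alpha\frac{\partial f^\alpha}{\partial x^i}\frac{\partial f^\alpha}{\partial x^j}\Big)_{1\le i,j\le n-1}<\frac{n-1}{n-2},$$
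then $f$ is affine. For $n\ge7$ and $m\ge2$ the constant cannot be replaced by any larger number.
\end{thm}

Nothing is assumed here about $\partial f/\partial x^n$. Both theorems rest on the following principle, in which $B$ is the second fundamental form.

\begin{thm}\label{crit}
Let $M^n$ be a complete submanifold of $\R^{n+m}$ with parallel mean curvature and $\inf_MJ>0$. If there is a bounded smooth function $F$ on $M$ with $\De F\ge|B|^2$, then $M$ is an affine $n$-plane.
\end{thm}

The auxiliary function is thus sufficient by itself, and the volume growth comes out of the proof. As a further application we obtain:

\begin{thm}\label{free}
Theorem \ref{known} holds without the assumption that $\De_f$ is bounded.
\end{thm}

We do not settle the case $k=n$, that is, the gap between $3$ and $9$. For $3\le n\le6$ we show that the constant in (\ref{hyp}) is optimal for cones, but we do not know the best constant for smooth complete submanifolds.

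In Section 2 we describe $J$ by Jordan angles and show that $M$ is fibered by curves over $E$. In Section 3 we compute and estimate $\De\log J$, grouping the terms in the manner of \cite{jxy2}. The auxiliary functions are constructed in Section 4.

Section 5 is the main part. Near the supremum of $F$, Brownian motion on $M$ hardly notices the curvature. Hence paths in a tangent plane can be followed in $M$, at all scales at once. Pushing these paths horizontally into the fibers shows that the whole of $M$ lies close to that plane and that the fibers never turn back far. It follows that the density at infinity is $1$. A blow-up argument then gives a curvature estimate without area bounds. The theorems above are proved in Section 6, where the examples are also given.

\section{Preliminaries on Jordan angles and horizontal projection}

Let $X:M^n\to\R^{n+m}$ be an isometric immersion. We write $\Pi$ for the orthogonal projection onto the tangent space, and $\xi^T,\xi^\perp$ for the tangential and normal parts of a vector $\xi$. Let $\pi_E$ be the orthogonal projection onto $E$, and put $\pi=\pi_E\circ X$.

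The Jordan angles $\theta_1,\dots,\theta_{n-1}\in[0,\frac\pi2]$ between $E$ and the tangent space are the angles whose cosines are the singular values of $\Pi|_E$. These cosines are also the singular values of $d\pi$, and
$$J=\prod_{i=1}^{n-1}\cos\theta_i=\big|\ep_1^T\wedge\dots\wedge\ep_{n-1}^T\big|$$
for any orthonormal basis $\{\ep_i\}$ of $E$. In particular $J\ge a$ implies $\cos\theta_i\ge a$ for every $i$.

Suppose that $M$ is complete and $J\ge a>0$. Then $\pi$ is a submersion. Its fibers $\G_x=\pi^{-1}(x)$ are complete curves, orthogonal to $E$. A tangent vector is called horizontal if it is orthogonal to the fiber. The horizontal lift of $\xi\in E$ has length at most $|\xi|/a$, so by completeness every segment in $E$ can be lifted. For $q\in M$ and $x\in E$, let $\H(q,x)\in\G_x$ be the endpoint of the horizontal lift, starting at $q$, of the segment from $\pi(q)$ to $x$. The map $\H$ is smooth, and
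\begin{equation}\label{lift}
|X(\H(q,x))-X(q)|\le a^{-1}|x-\pi(q)|.
\end{equation}
Moreover $\H:\G_0\times E\to M$ is a diffeomorphism, with inverse $q\mapsto(\H(q,0),\pi(q))$.

If $M$ is also simply connected, then each fiber is diffeomorphic to $\R$, and there is a unit vector field $\tau$ tangent to the fibers. It orders each fiber, and $\H(\cdot,0):\G_x\to\G_0$ preserves the order. As an $\R^{n+m}$-valued function, $\tau$ is locally a smooth function of the tangent plane, on the compact set of planes where $J\ge a$. Therefore
\begin{equation}\label{dtau}
|d\tau|\le C(n,m,a)|B|.
\end{equation}

\section{Laplacian estimates of the function $J$}

In this section $M$ is minimal and $J>0$. We put $\phi=-\log J$ and agree on the ranges
$$1\le i,j,l\le n-1,\qquad 1\le k\le n,\qquad 1\le\alpha\le m.$$
Enlarging the ambient space, we may assume $m\ge n-1$. At a given point we choose orthonormal bases $\{\ep_i\}$ of $E$, $\{e_k\}$ of the tangent space and $\{\nu_\alpha\}$ of the normal space, such that
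$$\ep_i=\cos\theta_i\,e_i+\sin\theta_i\,\nu_i.$$
Let $\la_i=\tan\theta_i$, and let $h_{\alpha,kk'}=\lan B(e_k,e_{k'}),\nu_\alpha\ran$.

\begin{lem}\label{formula}
At this point $\n_k\phi=-\sum_i\la_ih_{i,ik}$, and
\begin{equation}\label{lap}
\De\phi=\sum_{\alpha,i,k}h_{\alpha,ik}^2+\sum_{i,j,k}\la_i\la_jh_{i,jk}h_{j,ik}-\sum_{i,k}\la_i^2h_{i,nk}^2.
\end{equation}
\end{lem}

\begin{proof}
The functions $x_i=\lan X,\ep_i\ran$ are harmonic, and $\phi=-\frac12\log\det G$ with $G_{ij}=\lan\n x_i,\n x_j\ran$. At the point, $G_{ij}=\cos^2\theta_i\,\de_{ij}$ and $\operatorname{Hess}x_i=\sin\theta_i\lan B,\nu_i\ran$. Hence
$$\frac{\n_kG_{ij}}{\cos\theta_i\cos\theta_j}=\la_ih_{i,jk}+\la_jh_{j,ik}.$$
The Bochner formula and the Gauss equation give
$$\frac{\De G_{ii}}{2\cos^2\theta_i}=\la_i^2\,|\lan B,\nu_i\ran|^2-\sum_{\alpha,k}h_{\alpha,ik}^2 .$$
Now substitute into $\n_k\phi=-\frac12\operatorname{tr}(G^{-1}\n_kG)$ and
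$$\De\phi=-\tfrac12\operatorname{tr}(G^{-1}\De G)+\tfrac12\sum_k\operatorname{tr}\big((G^{-1}\n_kG)^2\big).\qedhere$$
\end{proof}

\begin{pro}\label{sub}
Let $a^2>\frac{n-2}{n-1}$, $a>0$. There are positive constants $K,c$, depending only on $n,m,a$, such that
$$\De\phi+K|\n\phi|^2\ge c|B|^2\qquad\text{wherever }J\ge a.$$
\end{pro}

\begin{proof}
Regard the expressions in Lemma \ref{formula} as functions of $(\la_i)$ and of a trace-free tensor $B$. The set where $\prod(1+\la_i^2)\le a^{-2}$ and $|B|=1$ is compact. So it suffices to show that $\De\phi>0$ whenever $B\ne0$ and $\n\phi=0$.

For $n=2$ the condition $\n\phi=0$ reads $\la_1h_{1,1k}=0$, and (\ref{lap}) reduces to $\frac12|B|^2$. Let $n\ge3$. Then
\begin{equation}\label{small}
\la_i^2+(1+\la_i^2)\sum_{j\ne i}\la_j^2\le J^{-2}-1<\frac1{n-2}\le1\qquad\text{for each }i.
\end{equation}
Using $h_{i,nn}=-\sum_jh_{i,jj}$, we write (\ref{lap}) as
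$$\De\phi=\sum_{\alpha\ge n}\sum_{i,k}h_{\alpha,ik}^2+\sum_ih_{i,in}^2+\sum_{i<j}I_{ij}+\sum_{i<j<l}II_{ijl}+\sum_iIII_i,$$
where
\begin{align*}
I_{ij}&=h_{i,jn}^2+h_{j,in}^2-(\la_ih_{i,jn}-\la_jh_{j,in})^2,\\
II_{ijl}&=(\la_ih_{i,jl}+\la_jh_{j,li}+\la_lh_{l,ij})^2\\
&\qquad+(2-\la_i^2)h_{i,jl}^2+(2-\la_j^2)h_{j,li}^2+(2-\la_l^2)h_{l,ij}^2,
\end{align*}
and, with $s=h_{i,ii}$, $y_j=h_{j,ji}$ and $z_j=h_{i,jj}$,
$$III_i=(1+\la_i^2)s^2+\sum_{j\ne i}\big[(2+\la_j^2)y_j^2+z_j^2+2\la_i\la_jy_jz_j\big]-\la_i^2\Big(s+\sum_{j\ne i}z_j\Big)^2.$$
By (\ref{small}) we have $\la_i^2+\la_j^2<1$, so $I_{ij}$ and $II_{ijl}$ are positive definite.

For $III_i$, put $\tilde z_j=z_j+\la_i\la_jy_j$. The condition $\n_i\phi=0$ says $\la_is=-\sum_{j\ne i}\la_jy_j$, whence
$$\la_i\Big(s+\sum_{j\ne i}z_j\Big)=\la_i\sum_{j\ne i}\tilde z_j-(1+\la_i^2)\sum_{j\ne i}\la_jy_j.$$
By the Cauchy-Schwarz inequality, the square of this quantity is at most $\kappa\sum_{j\ne i}(\tilde z_j^2+2y_j^2)$, where
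$$\kappa=(n-2)\la_i^2+\tfrac12(1+\la_i^2)^2\sum_{j\ne i}\la_j^2\le(n-2)(J^{-2}-1)<1.$$
Here we used (\ref{small}) and $\frac12(1+\la_i^2)\le1\le n-2$. The bracket in $III_i$ equals $\tilde z_j^2+(2+\la_j^2-\la_i^2\la_j^2)y_j^2$, which is at least $\tilde z_j^2+2y_j^2$. Therefore
$$III_i\ge s^2+(1-\kappa)\sum_{j\ne i}(\tilde z_j^2+2y_j^2).$$
Thus $\De\phi>0$ unless all $h_{\alpha,ik}$ vanish. In that case $B=0$, since $B$ is trace-free.
\end{proof}

\section{The construction of auxiliary functions}

\begin{lem}\label{F1}
Let $M$ be minimal, with $J\ge a>0$ and $a^2>\frac{n-2}{n-1}$. Then there is a smooth function $F$ with $\De F\ge|B|^2$ and $0\le F\le C(n,m,a)$.
\end{lem}

\begin{proof}
Since $0\le\phi\le-\log a$, Proposition \ref{sub} shows that $F=(cK)^{-1}e^{K\phi}$ has these properties.
\end{proof}

For oriented $n$-planes $P,P'$, let $w(P,P')$ be the inner product of their unit $n$-vectors. We use the following result, \cite[Theorem 3.1]{jxy2}. Let $M$ have parallel mean curvature, let $w=w(TM,P')$ for a fixed $P'$, and let $c>\frac13$. Then there is $K_0=K_0(c)>0$ such that
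\begin{equation}\label{cite}
\De(w^{-1})\ge K_0|B|^2\qquad\text{at every point where }w\ge c.
\end{equation}
The next construction follows the idea of \cite{jxy1,jxy3} of patching together the level sets of such functions.

\begin{lem}\label{F2}
Let $M$ be a graph with parallel mean curvature satisfying (\ref{jxy}), and let $E$ be spanned by the first $n-1$ coordinate vectors. Then $J\ge\beta^{-1}$, and there is a bounded smooth function $F$ with $\De F\ge|B|^2$.
\end{lem}

\begin{proof}
Let $\ep_1,\dots,\ep_{n+m}$ be the standard basis, and put
$$P_t=\ep_1\wedge\dots\wedge\ep_{n-1}\wedge(\cos t\,\ep_n+\sin t\,\ep_{n+1}),\qquad w_t=w(TM,P_t).$$
Then $|w_t|\le J$, and $w_t=r\cos(t-\vartheta)$ with
$$r=\De_f^{-1}\Big(1+\Big(\frac{\partial f^1}{\partial x^n}\Big)^2\Big)^{\frac12}\ge\beta^{-1},\qquad\vartheta=\arctan\frac{\partial f^1}{\partial x^n}.$$
Hence $J\ge r\ge\beta^{-1}$.

Fix $c\in(\frac13,\beta^{-1})$ and put $\Phi=\vartheta+\arccos(c/r)$. This is a bounded smooth function. At $t=\Phi$ we have $w_t=c$ and $\partial_tw_t=-\sigma$, where $\sigma=\sqrt{r^2-c^2}$ lies between two positive constants. We differentiate the identity $w_\Phi=c$ twice. With $t$ frozen at the value of $\Phi$ at the point considered, we get $\n w_t=\sigma\n\Phi$ and
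$$\sigma\De\Phi=\De w_t+2\lan\n w_{t+\frac\pi2},\n\Phi\ran-c|\n\Phi|^2.$$
Now $|\n w_{t+\frac\pi2}|\le|B|$, and (\ref{cite}) gives $\De w_t\le-K_0c^2|B|^2+2c^{-1}|\n w_t|^2$. By Young's inequality,
$$\De\Phi\le-c_1|B|^2+C_1|\n\Phi|^2$$
with positive constants $c_1,C_1$. A large multiple of $e^{-C_1\Phi}$ is the required function.
\end{proof}

\section{Volume and curvature estimates}

Until the end of the proof of Proposition \ref{flat} we assume:

\smallskip
\noindent{\bf (A)} {\it $M$ is complete and simply connected, has parallel mean curvature, and $\sup|B|<\infty$. Moreover $J\ge a>0$, and there is a smooth function $u$ with}
$$0\le u\le\Lambda,\qquad\inf_Mu=0,\qquad\De u\le-|B|^2.$$

The letter $C$ denotes constants depending only on $n,m,a,\Lambda$.

The Ricci curvature of $M$ is bounded below, so Brownian motion $Z_t$ on $M$ does not explode \cite{ya}. If it starts at $p$, then $\frac12\mathbb E\int_0^t|B|^2(Z_s)\,ds\le u(p)$ for all $t$. The mean curvature vector $H$ has constant length and $|H|^2\le n|B|^2$. Hence $H=0$, and $M$ is minimal.

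Multiplying the inequality for $u$ by $\chi^2/(1+u)$ and integrating by parts, we obtain a stability inequality of the kind used in \cite{x-y,d}:
\begin{equation}\label{stab}
\int_M|B|^2\chi^2\le(1+\Lambda)\int_M|\n\chi|^2
\end{equation}
for every compactly supported Lipschitz function $\chi$.

Given $p\in M$, we place the origin at $X(p)$ and put $P=T_pM$. We write $X=z+y$ with $z\in P$ and $y\perp P$, and set
$$T=|\n y|^2=n-|\n z|^2=\tfrac12|\Pi-\Pi(p)|^2 .$$

\begin{lem}\label{follow}
For $\eta,L>0$ there is $\epsilon=\epsilon(n,\eta,L)>0$ such that the following holds if $u(p)<\epsilon$. For every $R>0$ and every path $\sigma:[0,1]\to P$ with $\sigma(0)=0$ and Lipschitz constant at most $LR$, there is a continuous path $c:[0,1]\to M$ with
$$c(0)=p,\qquad|X\circ c-\sigma|\le\eta R.$$
\end{lem}

\begin{proof}
Let $W$ be a Brownian motion in $\R^{n+m}$. We realize the Brownian motion $Z$ starting at $p$ as the solution of $dZ=\Pi(Z)\circ dW$; see \cite[Chapter 3]{hs}. Since $\De X=0$, It\^o's formula gives
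$$X(Z_t)=\int_0^t\Pi(Z_s)\,dW_s.$$
Apply the Bochner formula to the $n$ components of $z$. The Ricci tensor is nonpositive with trace $-|B|^2$, so $\De T\le2|B|^2$. Thus $T+2u$ is nonnegative and superharmonic, and $\mathbb E\,T(Z_t)\le2u(p)$ for all $t$. By Doob's inequality,
$$\mathbb E\sup_{t\le R^2}|X(Z_t)-\Pi(p)W_t|^2\le4\int_0^{R^2}2\,\mathbb E\,T(Z_t)\,dt\le16\epsilon R^2.$$
So the event $\sup_{t\le R^2}|X(Z_t)-\Pi(p)W_t|>\frac12\eta R$ has probability at most $64\epsilon\eta^{-2}$.

On the other hand, $\Pi(p)W$ is a Brownian motion in $P$. By scaling and the Cameron-Martin formula, the event
$$\sup_{t\le1}|\Pi(p)W_{R^2t}-\sigma(t)|\le\tfrac12\eta R$$
has probability at least some $\kappa(n,\eta,L)>0$. If $64\epsilon\eta^{-2}<\kappa$, there is a sample in the second event and not in the first. We take $c(t)=Z_{R^2t}$ for this sample.
\end{proof}

Fix a unit vector $e\in P$ tangent to the fiber at $p$, so that $e\perp E$. Put $\zeta=\lan X,e\ran$ and $M_R=\{|X|<R\}$.

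\begin{lem}\label{arc}
Let $\tilde c:[0,1]\to\G_x$ be continuous, with $|X(\tilde c(t))-z_0-t\ell e|\le\rho$ for all $t$, where $\ell>0$. Let $I$ be the arc of $\G_x$ from $\tilde c(0)$ to $\tilde c(1)$. Then $X(I)$ lies within distance $\rho$ of the segment $[z_0,z_0+\ell e]$, and $\zeta(q')\ge\zeta(q)-2\rho$ whenever $q'$ comes after $q$ on $I$. The same holds with $(e,\zeta)$ replaced by $(-e,-\zeta)$.
\end{lem}

\begin{proof}
Since $\G_x$ is a line, $\tilde c$ visits every point of $I$, and its first visit to $q$ precedes its first visit to $q'$.
\end{proof}

\begin{pro}\label{coarse}
Let $0<\de\le\frac1{100}$. There are a point $p$ and a choice of the sign of $\tau$ such that:
\begin{enumerate}
\item[(i)] $X$ is proper;
\item[(ii)] $|y|\le\de|X|$ on $M$;
\item[(iii)] for every $R>0$, if $q<q'$ lie on the same fiber and both belong to $M_R$, then $\zeta(q')\ge\zeta(q)-2\de R$.
\end{enumerate}
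\end{pro}

\begin{proof}
Put $b=1+a^{-1}$, $\eta=\de/b$ and $L=16b$. Choose $p$ with $u(p)<\epsilon(n,\eta,L)$. We shall use the following consequence of (\ref{lift}): if $c$ is the path of Lemma \ref{follow} and $\pi_E\sigma(t)=x$, then
\begin{equation}\label{push}
|X(\H(c(t),x))-\sigma(t)|\le\eta R+a^{-1}\eta R=\de R.
\end{equation}

{\it Step 1. The fiber $\G_0$ through $p$.} Let $R=2^k$, $k\in\mathbb Z$. Apply Lemma \ref{follow} to $\sigma(t)=\pm tRe$, and Lemma \ref{arc} to $\H(c(t),0)$. We get arcs $I_\pm(R)\subset\G_0$ from $p$ to points $q_\pm(R)$, such that
$$\pm\zeta(q_\pm(R))\ge(1-\de)R,\qquad\pm\zeta\ge-\de R\ \text{ and }\ |X|\le(1+\de)R\ \text{ on }I_\pm(R).$$
Neither arc contains the far endpoint of the other, so they lie on opposite sides of $p$. Let $I(R)$ be their union, run from $q_-(R)$ to $q_+(R)$. Between any two of its points, taken in this order, $\zeta$ decreases by at most $2\de R$.

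The endpoints of $I(2R)$ are not in $I(R)$, so $I(R)\subset I(2R)$. Since $\zeta\le2\de R$ on $I_-(2R)$, the point $q_+(R)$ belongs to $I_+(2R)$. Thus all these arcs induce the same orientation of $\G_0$, and we choose $\tau$ to agree with it. The arcs exhaust $\G_0$, because the lengths of both halves tend to infinity.

A point of $I(2R)\setminus I(R)$ lies beyond $q_+(R)$ or before $q_-(R)$. Hence it satisfies $|\zeta|\ge(1-5\de)R\ge R/2$. It follows that $\G_0\cap M_{R/2}\subset I(R)$ for every $R=2^k$. So $X|_{\G_0}$ is proper, and for every $R>0$
\begin{equation}\label{central}
\zeta(q')\ge\zeta(q)-8\de R\qquad\text{if }q<q'\text{ in }\G_0\cap M_R.
\end{equation}

{\it Step 2. Properness.} If $q\in M_R$, then $|\pi(q)|<R$, and $\H(q,0)\in\G_0\cap M_{bR}$ by (\ref{lift}). So $M_R$ is contained in the image of a compact subset of $\G_0\times E$ under $\H$. This proves (i).

Next let $|x|<R$ and let $q\le q'$ be points of $\G_x\cap M_{5bR}$. Their images under $\H(\cdot,0)$ lie in $M_{6bR}$ and are in the same order. By (\ref{lift}) and (\ref{central}),
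\begin{equation}\label{rough}
\zeta(q')\ge\zeta(q)-2a^{-1}R-48\de bR>\zeta(q)-(3b-2)R.
\end{equation}

{\it Step 3. The other fibers.} Let $R>0$, and suppose that $\G_x$ meets $M_R$, so that $|x|<R$. Choose $z_0\in P\cap e^\perp$ with $\pi_Ez_0=x$. Then $|z_0|\le R/a$. Let $\sigma$ run linearly from $0$ to $z_0-4bRe$ on $[0,\frac12]$, and from there to $z_0+4bRe$ on $[\frac12,1]$. Its Lipschitz constant is at most $LR$.

By (\ref{push}), Lemma \ref{arc} applies with $\rho=\de R$ to the path $\H(c(t),x)$, $\frac12\le t\le1$. Its initial and final points $q_-,q_+\in\G_x$ lie in $M_{5bR}$ and satisfy $\pm\zeta(q_\pm)\ge(4b-\de)R$. Let $q\in\G_x\cap M_R$, so that $|\zeta(q)|<R$. Then (\ref{rough}) excludes both $q\le q_-$ and $q_+\le q$. Hence $q_-<q<q_+$.

So all of $\G_x\cap M_R$ lies on the arc from $q_-$ to $q_+$, and this arc is positively oriented. Lemma \ref{arc} now gives (iii), and also $|y|\le\de R$ on $M_R$. Since $R$ is arbitrary, (ii) follows.
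\end{proof}

From now on $\de\le\min\{\frac a{24},\frac1{100n}\}$, the point $p$ is given by Proposition \ref{coarse}, and $V(R)=\Vol(M_R)$. This volume is finite by (i). Much finer volume bounds for minimal submanifolds confined near a plane are due to Colding-Minicozzi \cite{c-m}. We need only the following simple one.

\begin{lem}\label{double}
$V(2R)\le C(n)V(R)$ for all $R>0$.
\end{lem}

\begin{proof}
By scaling we take $R=1$. By (ii), $|z|\ge\frac12|X|$ and $8n|y|\le\frac14|z|$. The function $\psi=9-|z|^2+8n|y|^2$ satisfies
$$9-|X|^2\le\psi\le9-\tfrac18|X|^2,\qquad\De\psi=-2n+2(8n+1)T.$$
In particular $\psi_+$ has compact support. If $T\ge\frac14$, then $\De\psi\ge2n$. If $T<\frac14$, then $|z^\perp|^2\le T|z|^2$ gives $|z^T|\ge\frac34|z|$, and so
$$|\n\psi|=2|z^T-8ny^T|\ge|z|\ge\tfrac12|X|.$$
Take $k=72n+5$. In both cases the function
$$\De\psi_+^k=k\psi_+^{k-2}\big((k-1)|\n\psi|^2+\psi\De\psi\big)$$
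is nonnegative outside $M_1$ and at least $1$ on $M_2\setminus M_1$. On $M_1$ it is at least $-C(n)$. Its integral over $M$ vanishes, and the lemma follows.
\end{proof}

\begin{pro}\label{flat}
Under {\rm (A)}, $M$ is an affine $n$-plane.
\end{pro}

\begin{proof}
Since $\De y=0$, we have $\int T\chi^2\le4\int|y|^2|\n\chi|^2$. We use standard cut-off functions of $|X|$ in this inequality and in (\ref{stab}). Together with (ii) and Lemma \ref{double}, this gives
\begin{equation}\label{two}
\int_{M_{2R}}T\le C\de^2V(R),\qquad\int_{M_{3R}}|B|^2\le CR^{-2}V(R).
\end{equation}

{\it Step 1. The fibers seldom run backward.} Put
$$S=\{q\in M_{2R}:\lan\tau,e\ran\le-a/2\}.$$
Cut a fiber $\G_x$ into consecutive arcs of length $l=24\de R/a\le R$. An arc $I$ which meets $S$ lies in $M_{3R}$. By (iii), the mean value of $\lan\tau,e\ran=d\zeta/ds$ over $I$ is at least $-6\de R/l=-a/4$. Therefore $\int_I|d\tau|\ge a/4$. By (\ref{dtau}) and the Cauchy-Schwarz inequality, $l\le Cl^2\int_I|B|^2$. Summing over these arcs,
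$$\text{length}(S\cap\G_x)\le Cl^2\int_{\G_x\cap M_{3R}}|B|^2.$$
We integrate over $x\in E$. The coarea formula, the bounds $a\le J\le1$ and (\ref{two}) yield
\begin{equation}\label{back}
\Vol(S)\le C\de^2V(R).
\end{equation}

{\it Step 2. The volume estimate.} Let $Q$ be the orthogonal projection onto $E\oplus\R e$, so that $QX=(\pi,\zeta)$. The map $Q|_P$ has Jacobian $J_0=J(p)\ge a$, and its inverse has norm at most $a^{-1}$. Put
$$R'=(1+\de/a)R,\qquad D=Q\big(\{\xi\in P:|\xi|<R'\}\big),\qquad N=\{QX\in D\}\subset M.$$
By (ii), $(Q|_P)^{-1}QX$ differs from $z$ by at most $\de|X|/a$. Hence $M_R\subset N\subset M_{2R}$.

Let $j=J\lan\tau,e\ran$ and $D_x=\{t:(x,t)\in D\}$. The integral $\int_{\G_x}\mathbf 1_{D_x}(\zeta)\,d\zeta$ is the difference of two values of a primitive of $\mathbf 1_{D_x}$. So it is at most the length of $D_x$. By the coarea formula,
\begin{equation}\label{degree}
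\int_Nj=\int_E\Big(\int_{\G_x}\mathbf 1_{D_x}(\zeta)\,d\zeta\Big)dx\le\Vol(D)=J_0\,\omega_nR'^n,
\end{equation}
where $\omega_n$ is the volume of the unit $n$-ball.

Now $|j|$ is the Jacobian of $Q$ on the tangent plane, which is a Lipschitz function of that plane. Thus $\big||j|-J_0\big|\le C_0\sqrt T$, with $C_0=C_0(n,m)$. On $N\setminus S$ we have $j>-J_0/2$. If $j<0$ at such a point, then $C_0\sqrt T\ge J_0/2$. It follows that
$$j\ge J_0-3C_0\sqrt T-2\cdot\mathbf 1_S\qquad\text{on }N.$$
We insert this into (\ref{degree}) and use (\ref{two}), (\ref{back}) and Lemma \ref{double}. The result is
$$V(R)\le\Vol(N)\le\omega_n(1+\de/a)^nR^n+C\de V(R)\qquad\text{for all }R>0.$$

{\it Step 3. Conclusion.} By the monotonicity formula, $V(R)/(\omega_nR^n)$ is nondecreasing and at least $1$. Its limit $\Theta$ as $R\to\infty$ does not depend on the center. Step 2 gives $\Theta\le1+C\de$ for all small $\de$, so $\Theta=1$. Then equality holds in the monotonicity formula about every point $X(q)$, that is, $(X-X(q))^\perp\equiv0$ for every $q\in M$. Hence $X(M)$ lies in an affine $n$-plane. By completeness $X$ is an isometry onto that plane.
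\end{proof}

We now drop assumption (A).

\begin{thm}\label{curv}
Let $M^n$ be a submanifold of $\R^{n+m}$ with parallel mean curvature and $J\ge a>0$. Let $F$ be a smooth function on $M$ with $\De F\ge|B|^2$ and $\sup F-\inf F\le\Lambda$. If the closed geodesic ball of radius $R$ about $p$ is compact, then
$$|B|(p)\le\frac{C(n,m,a,\Lambda)}R.$$
\end{thm}

\begin{proof}
Suppose not. We use the usual point-picking argument, and note that the hypotheses are invariant under scaling. After rigid motions we get pointed submanifolds $(M_k,p_k)$ satisfying the hypotheses with the same $E$, such that $|B_k|(p_k)=1$ and $|B_k|\le2$ on compact geodesic balls about $p_k$ whose radii tend to infinity. Their Gauss maps are harmonic \cite{r-v}, so all derivatives of $B_k$ are locally bounded. A subsequence converges smoothly, in the pointed sense, to a complete immersed submanifold $M_\infty$. It has parallel mean curvature, $J\ge a$, $|B|\le2$, and $|B|=1$ at the base point. It is noncompact, since it submerses onto $E$.

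Let $\Omega\subset M_\infty$ be a smooth relatively compact domain, identified with a domain in $M_k$ for large $k$. Solve $\De_ku_k=-|B_k|^2$ in $\Omega$ with zero boundary values. The maximum principle gives $0\le u_k\le\sup F_k-F_k\le\Lambda$. Hence the solution $u_\Omega$ of the same problem on $M_\infty$ satisfies $0\le u_\Omega\le\Lambda$. As $\Omega$ exhausts $M_\infty$, these functions increase to a smooth function $u$ with $0\le u\le\Lambda$ and $\De u=-|B|^2$.

After subtracting $\inf u$, we see that the universal cover of $M_\infty$ satisfies (A). By Proposition \ref{flat} it is flat, which is a contradiction.
\end{proof}

\section{Bernstein type theorems and related results}

\begin{proof}[Proof of Theorems \ref{crit} and \ref{free}]
Letting $R\to\infty$ in Theorem \ref{curv} gives $B\equiv0$. This proves Theorem \ref{crit}. Theorem \ref{free} follows from it and Lemma \ref{F2}.
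\end{proof}

For the optimality we need examples. Let $d=n-2$, $\mu\in\{0,1\}$ and $g_0>1$. Let $g(\rho)$ be the regular solution of
\begin{equation}\label{ode}
\frac{g''}{1+g'^2}+\frac{d\,g'}\rho=\frac g{\mu+g^2},\qquad g(0)=g_0,\quad g'(0)=0.
\end{equation}
Define
$$X_\mu(x,t)=\big(x,\ \mu t,\ g(|x|)e^{\sqrt{-1}\,t}\big)\in\R^{n-1}\times\R\times\mathbb C,$$
and let $E$ be the first factor.

For $\mu=0$ the image is an $O(n-1)\times O(2)$-invariant hypersurface in $\R^{n+1}$, and (\ref{ode}) is its minimal surface equation. These hypersurfaces are well known; see for instance \cite{f-s}. For $\mu=1$ the image is the graph of $f(x,t)=g(|x|)e^{\sqrt{-1}\,t}$, and (\ref{ode}) is the minimal surface system for $f$. In both cases $\partial_tX_\mu$ is orthogonal to $E$ and to the vectors $\partial_{x^i}X_\mu$. Therefore
\begin{equation}\label{Jex}
J^{-2}=\det\big(\lan\partial_{x^i}X_\mu,\partial_{x^j}X_\mu\ran\big)=1+g'^2.
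\end{equation}
The slope is estimated by a phase plane argument of the type going back to \cite{b-d-g}.

\begin{lem}\label{ex}
Let $n\ge7$ and $\kappa=1-\mu g_0^{-2}$. Then $g$ exists on $[0,\infty)$, and $g'^2<\dfrac1{\kappa(n-2)}$.
\end{lem}

\begin{proof}
We have $g''(0)>0$, and by (\ref{ode}) also $g''>0$ at any later zero of $g'$. Hence $g'>0$ and $g>g_0$ for $\rho>0$. Put
$$U=\sqrt{\frac\kappa d}\,\frac{\rho g}{\mu+g^2},\qquad S=\sqrt{\kappa d}\,g',$$
and let a dot denote $\rho\frac{d}{d\rho}$. From (\ref{ode}) and $1-\mu g^{-2}\ge\kappa$ we obtain
$$\dot U\le U(1-US),\qquad\dot S=(d+\kappa^{-1}S^2)(U-S).$$
As $\rho\to0$ we have $U\to0$ and $S/U\to\frac d{d+1}$. So $U^2<S<1$ for small $\rho>0$. We claim that these inequalities persist.

As long as they hold, $U<1$, and so $\dot S\le(d+\kappa^{-1})(1-S)$. Thus $S$ cannot reach $1$ at a finite $\rho$. If $S=U^2$ for the first time, then $0<U<1$ there. Since $d\ge5$ and $\kappa\le1$,
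\begin{align*}
\dot S-2U\dot U&\ge(5+U^4)\,U(1-U)-2U^2(1-U^3)\\
&=U(1-U)^2(5+3U+U^2-U^3)>0,
\end{align*}
which is impossible. So $S<1$ throughout, and this bound on $g'$ also gives global existence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Lemma \ref{F1} and Theorem \ref{crit}. For $n\ge7$, the image of $X_0$ is a properly embedded minimal hypersurface diffeomorphic to $\R^{n-1}\times S^1$. By (\ref{Jex}) and Lemma \ref{ex} with $\kappa=1$, it satisfies $J^{-2}<\frac{n-1}{n-2}$ everywhere. It may be regarded as a submanifold of $\R^{n+m}$ for any $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
Let $E$ be spanned by the first $n-1$ coordinate vectors, and let $A$ be the determinant in the statement. The unit tangent $(n-1)$-vector $A^{-1/2}\,\partial_1X\wedge\dots\wedge\partial_{n-1}X$ has inner product $A^{-1/2}$ with $\ep_1\wedge\dots\wedge\ep_{n-1}$. Hence $J^2\ge A^{-1}$, and Theorem \ref{main} applies.

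For $n\ge7$, the map $X_1$ gives a non-affine entire minimal graph of codimension $2$. By (\ref{Jex}) and Lemma \ref{ex},
$$A<1+\frac1{(n-2)(1-g_0^{-2})}.$$
The right side tends to $\frac{n-1}{n-2}$ as $g_0\to\infty$.
\end{proof}

There are two further consequences of Lemma \ref{F1}. The first follows at once from Theorem \ref{curv}.

\begin{thm}
Let $M^n$ be a minimal submanifold of $\R^{n+m}$, not necessarily complete, with $J\ge a>0$ and $a^2>\frac{n-2}{n-1}$. If the closed geodesic ball of radius $R$ about $p$ is compact, then $|B|(p)\le C(n,m,a)R^{-1}$.
\end{thm}

\begin{thm}
Let $n\ge3$, and let $\Sigma^{n-1}$ be a closed minimal submanifold of $S^{n+m-1}$. If the cone over $\Sigma$ satisfies $J^2>\frac{n-2}{n-1}$ away from its vertex, then $\Sigma$ is totally geodesic. The constant is optimal for every $n\ge3$.
\end{thm}

\begin{proof}
By compactness of $\Sigma$, Lemma \ref{F1} applies to the cone. The function $F$ is homogeneous of degree zero, so $\int_\Sigma|B|^2\le\int_\Sigma\De F=0$. The function $g=\rho/\sqrt{n-2}$ solves the differential equation in (\ref{ode}) with $\mu=0$. It defines the cone over the Clifford hypersurface $S^{n-2}\times S^1$, on which $J^2\equiv\frac{n-2}{n-1}$.
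\end{proof}

\begin{rem}
Neither hypothesis of Theorem \ref{crit} can be omitted. The hypersurface $X_0$ has $\inf J>0$. On the catenoid of dimension $n\ge3$ the Green potential of $|B|^2$ is bounded, so a function $F$ exists.
\end{rem}

\end{document}
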